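# Quasilinear wave equations below the Smith–Tataru exponent, and down to scaling in high dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that general quasilinear wave equations, with no null condition, are locally well-posed below $H^{(n+1)/2}$ in every dimension $n\ge4$. This answers a problem from Tataru's 2002 ICM address. In all sufficiently high dimensions we obtain the full subcritical range $s>n/2$.

## 1. Introduction

For $u:\mathbb R^{1+n}\to\mathbb R^m$ consider
$$g^{\alpha\beta}(u)\partial_\alpha\partial_\beta u=q^{\alpha\beta}(u)(\partial_\alpha u,\partial_\beta u),\qquad u[0]=(u,\partial_tu)|_{t=0}\in\mathcal H^s=H^s\times H^{s-1}.\tag{1}$$
Here $g,q$ are smooth, $g$ is Lorentzian, the time slices are spacelike, and $g^{00}=-1$. The scaling exponent is $n/2$.

**Previous results.** Local well-posedness is classical for $s>n/2+1$ [HKM]. Work of Bahouri–Chemin and Tataru lowered this to $s>n/2+2/3$ for $n\ge3$ [BC1, T1]. The best general result is that of Smith and Tataru [ST]: $s>(n+1)/2$ for $n=3,4,5$. Their restriction $n\le5$ is regarded as technical.

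That result is sharp for $n=3$ [L]. For $n\ge4$ the known counterexamples reach only $\max(n/2,(n+5)/4)$, and Tataru [T2] posed the open problem: *"Improve the above result in dimension $n\ge4$."* Lower exponents were known for semilinear equations ([T3] and the references in [W]), for radial solutions [W], and for special equations [BC2, AIT].

We call (1) *locally well-posed in $\mathcal H^s$* if for every $M$ there is $T>0$ such that:

* $H^\infty$ data of $\mathcal H^s$ norm less than $M$ have smooth solutions on $[0,T]$;
* the solution map extends to a continuous map from this ball to $C([0,T];\mathcal H^s)$, Lipschitz for the $\mathcal H^{s-1}$ distance.

As in [AIT], rough solutions are unique as limits of smooth ones.

**Theorem 1.**

**(a)** For every $n\ge4$ there is $s_n<(n+1)/2$, depending only on $n$, such that (1) is locally well-posed in $\mathcal H^s$ for all $s>s_n$.

**(b)** There is an absolute constant $n_0$ such that one can take $s_n=n/2$ for all $n\ge n_0$.

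Part (b) is sharp up to the endpoint. Indeed, if $\Box\phi=0$ then $u=\log\phi$ solves an equation of type (1), and rescaling a solution that blows up rules out $s<n/2$. We do not compute $n_0$, and we do not claim the optimal $s_n$ for $n<n_0$.

**Method.** The key idea comes from Ai, Ifrim and Tataru [AIT]. They correct a multiplier, one frequency at a time, until its time derivative is *balanced*: it costs two factors $|D|^{1/2}g$ instead of one factor $\partial g$. They rely on the null structure of the minimal surface equation.

We replace null structure by the smallness of the resonant set, as in the semilinear works [T3, S], and we correct the *velocity operator* of a wave. The corrected velocities enter an interaction Morawetz inequality, which replaces Strichartz estimates. The use of such inequalities for bilinear bounds follows [PV, IT1].

## 2. Setup

Until the last step of Section 8, $u$ is a small $H^\infty$ solution on $[0,T]$, $T\le1$, and $g(0)$ is the Minkowski metric. Put
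$$s=\tfrac n2+\delta,\quad 0<\delta<\tfrac12,\qquad \alpha=\tfrac12-\delta,\qquad\beta=\tfrac{1-\delta}2,\qquad\gamma=\tfrac{n-2-k}2 .$$
The letter $d$ denotes an **absolute** exponent, independent of $n,\delta,k$, which we enlarge finitely many times. Other constants may depend on $n,\delta,g,q$, and $N$ is as large as needed. There are two choices of parameters.

* **Case I.** Here $k=6$, $n$ is so large that $\gamma>d+3$, and $\delta$ is arbitrary. Set $b=1$ and $c=\delta/10$.
* **Case II.** Here $n\ge4$ and $k=2-c_0$, with a small $c_0(n)>0$ fixed in Section 6. Set $b=1/(10d)$ and $c=\min(b\gamma/4,10^{-4})$. The number $\alpha\ll c$ is chosen last.

In both cases, with $\theta$ dyadic,
$$\sum_{\nu^{-b}\le\theta\le1}\theta^{\gamma-d}\lesssim\nu^{\delta/4},\qquad \alpha-b\gamma\le-2c,\qquad c\le\delta/10.\tag{2}$$

**Operators.** Frequencies are dyadic and at least $1$. Let $\Delta_\lambda$ be the Littlewood–Paley projections and $\tilde\Delta_\lambda$ fattened versions. Write $u_\lambda=\Delta_\lambda u$ and $U_\Lambda=\sum_{\nu\le\Lambda}u_\nu$. Let $\mathrm{Op}(a)=a(U_\Lambda(t,x),D)$, and let $\mathrm{Op}^s(a)$ be its self-adjoint part.

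If $a(U,\lambda\xi)$ is smooth and compactly supported, then $\mathrm{Op}(a)=\int K(U_\Lambda(x),y)\tau_y\,dy$. Here $\tau_y$ is translation and $K$ is Schwartz at scale $1/\lambda$. A *gradient operator* is a rapidly convergent superposition of products of such translations, smooth functions of $U_\Lambda$, and exactly one factor $\partial U_\Lambda$. By the fundamental theorem of calculus, the errors in the product and adjoint rules for these symbols are $\lambda^{-1}$ times gradient operators.

Let $p(U,\xi)>0$ be the root for which $(-p,\xi)$ is $g(U)$-null. It is a Euclidean norm plus a small linear function, so
$$p(\xi)+p(\eta)-p(\xi+\eta)\gtrsim\min(|\xi|,|\eta|)\,\angle(\xi,\eta)^2.\tag{3}$$
Fix a smooth $F$ with $0\le F'\le1$, constant near $0$ and near $\infty$, and with $F(t)=t$ on a large interval around $1$. Put $p_\lambda=\lambda F(p/\lambda)$. Thus $p_\lambda=p$ on the supports of all the cutoffs at frequency $\sim\lambda$ that we apply to solutions. Define
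$$P^{\lambda,\Lambda}=\mathrm{Op}^s(p_\lambda),\qquad P_\lambda=P^{\lambda,\lambda},\qquad L_\lambda=\partial_t+iP_\lambda,$$
with the convention $P_1=0$. The propagator $S_\lambda(t)$ is unitary. A *free $\lambda$-solution* is $S_\lambda(t)f_0$ with $\|f_0\|_2=1$.

**Spaces.** Let $X_\lambda=S_\lambda\mathsf U^2$, where $\mathsf U^2$ is the atomic space generated by step functions $\sum1_{I_j}f_j$ with $\sum\|f_j\|_2^2\le1$. Let $\mathsf V^2$ be the space of functions of bounded quadratic variation. We use the following facts [HHK, §2].

* **(X1)** $L^2_t$ estimates for free solutions extend to $X_\lambda$.
* **(X2)** For each $\nu$, a unit vector $f\in X_\lambda$ splits as $f^\flat+f^\sharp$. Both parts are bounded in $X_\lambda$, with $\|f^\sharp\|_{L^2}\lesssim\nu^{-1/2}$ and $\|L_\lambda f^\flat\|_{L^2}\lesssim\nu^{1/2}$.
* **(X3)** $\|w\|_{X_\lambda}\lesssim\|w(0)\|_2+\sup|\int\langle L_\lambda w,f'\rangle dt|$, the supremum being over the unit ball of $S_\lambda\mathsf V^2$. A functional bounded by $A$ on $X_\lambda$ and by $A'\ge A$ on $L^\infty L^2$ is bounded by $CA\log(2A'/A)$ on $S_\lambda\mathsf V^2$.

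**Half waves.** Let $v$ solve the linearization of (1). Examples are the components of $\partial u$. Put $z_\lambda[v]=(v_\lambda,\lambda^{-1}\partial_tv_\lambda)$ and $N_\lambda=-g^{\alpha\beta}(U_\lambda)\partial_\alpha\partial_\beta v_\lambda$.

Let $\Pi(U,\xi)$ be the spectral projection of the first order system for $z_\lambda$ belonging to the eigenvalue $-ip$. Set $w_\lambda=\tilde\Delta_\lambda\mathrm{Op}(\Pi)z_\lambda$ with $\Lambda=\lambda$, and $w_1=z_1/2$. Then $z_\lambda=2\operatorname{Re}w_\lambda$, and for $\lambda>1$
$$L_\lambda w_\lambda=E_1w_\lambda+\tilde\Delta_\lambda E_2z_\lambda+\tilde\Delta_\lambda\mathrm{Op}(\Pi)(0,\lambda^{-1}N_\lambda),\tag{4}$$
with gradient operators $E_1,E_2$.

**The bootstrap.** Put $M_{\rho,r}G(x)=\sup_{|z-x|\le r}\|G\|_{L^2(B(z,\rho))}$. A function $G$ at frequency $\mu$ has *collision bound $A$* if $\|G\|_{L^\infty L^2}\le A$ and
$$\|(M_{R/\mu,r}G)f\|_{L^2_{t,x}}\le A\Big(r+\frac R{\min(\mu,\lambda)}\Big)^{1/2}R^{k/2}\tag{5}$$
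for all $R\ge1$, $r>0$, all $\lambda$, and all free $\lambda$-solutions $f$. For a small $\varepsilon$ we assume:

**(B)** $\|u_1\|_{L^\infty L^2}\le\varepsilon$, and each $z_\nu[\partial u]$ has collision bound $\varepsilon\nu^{1-s}$.

The main estimate is the following.

**Theorem 2.** Under (B), if $f_1$ is a free $\mu$-solution, then $\tilde\Delta_\mu f_1$ has collision bound $O(1)$.

## 3. Weights, waves and words

A *$\nu$-weight* is a positive function with $h(t,x)\le(1+\nu|x-y|)h(t,y)$. Put
$$\|h\|_\nu=\sup\{(1+\nu/\lambda)^{-1/2}\|hf\|_{L^2_{t,x}}:\ \lambda\ge1,\ f\text{ a free $\lambda$-solution}\}.$$
Let $[\phi]_\nu$ be the infimum of $\|h\|_\nu$ over $\nu$-weights $h\ge|\phi|$. Write $m_RG(x)=\nu^{n/2}\|G\|_{L^2(B(x,R/\nu))}$.

**Definition.** A *$\nu$-wave* of size 1 is a function $G$ with spectrum in $|\eta|\sim\nu$ such that, with $H=(\partial_t+ip(U_\nu,D))G$ and for all $R\ge1$:

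* $\|G\|_{L^\infty L^2}+\nu^{-1}\|H\|_{L^\infty L^2}\le\nu^{1-s}$;
* $m_RG\le h_R$ for a $(\nu/R)$-weight with $\|h_R\|_\nu\le R^{(k+1)/2}\nu^\alpha$;
* $[(m_RH)^{1/2}]_\nu\le R^{(k+1)/2}\nu^\beta$.

A wave of size $A$ is $A$ times such a function. Since $m_RH\le\nu^{2-\delta}$, we also have $[m_RH]_\nu\le R^{(k+1)/2}\nu^{1+\alpha}$. Hence $[G]_\nu+\nu^{-1}[\partial G]_\nu\lesssim\nu^\alpha$. Factors of frequency $1$ are bounded together with their derivatives. They are always estimated by constant weights and need no normal form.

**Expansion of $N_\lambda$.** Give the entries of $Y=(u,\partial u,v,\nabla\partial u,\partial v,\nabla\partial v)$ the orders $0,1,1,2,2,3$. The linearized equation reads $\partial_t^2v-\nabla\cdot\nabla v=\mathcal F(Y)$. The function $\mathcal F$ has total order 3, is linear in $v$, and vanishes to second order at $0$.

Telescope $\mathcal F(Y)$ in the highest frequency $\nu_2$, then in the next frequency $\nu_1\le\nu_2$. This writes $\lambda^{-1}\Delta_\lambda\mathcal F$ as a sum of terms
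$$\frac{\nu_2}\lambda\Delta_\lambda(aG_1G_2).\tag{6}$$
Here $G_i$ is an order zero multiplier applied to $z_{\nu_i}[\partial u]$ or $z_{\nu_i}[v]$, or is $u_1$. The coefficient $a$ is a normalized average of $\mathcal F''$ evaluated on frequencies $\le\nu_1$, so $|\nabla^ja|\lesssim\nu_1^j$. If $a$ contains $v$, its bounds carry the size of $v$. There are three types:

1. $\lambda/8\le\nu_2\le8\lambda$.
2. $\nu_2>8\lambda$ and $\nu_1\ge\nu_2/64$.
3. All other terms. Only frequencies $\gtrsim\max(\lambda,\nu_2)$ of $a$ contribute, which gains $(\nu_1/\max(\lambda,\nu_2))^N$.

When $G_2$ comes from $\nabla\partial v$, (6) has an extra factor $\nu_2/\nu_1$. This matters only for type 1 with $\nu_1\le\lambda/16$. In $N_\lambda$ those terms combine with the principal part to give $[\Delta_\lambda,g(U_{\lambda/16})]\nabla\partial v_{\sim\lambda}$ and $(g(U_{\lambda/16})-g(U_\lambda))\nabla\partial v_\lambda$. So they contribute gradient operators applied to $z_{\lambda'}[v]$, $\lambda'\sim\lambda$.

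**Lemma 3.** Assume (B). If each $z_\nu[v]$ has collision bound $A\nu^{1-s}$, then $w_\lambda[v]$ is a $\lambda$-wave of size $O(A)$. Order zero multipliers preserve waves, and translation by $y$ multiplies the size of a $\nu$-wave by at most $C\langle\nu y\rangle^C$.

*Proof.* Take $A=1$. The least $(\lambda/R)$-weight above $m_Rw_\lambda$ is at most $C\lambda^{n/2}\sum_j2^{-j}M_{R/\lambda,2^jR/\lambda}w_\lambda$. So (5) gives the second condition. The first follows from Bernstein's inequality.

For the third we use (4). In gradient operators and terms of type 1, bound the lower frequency factor by its weight, which varies by a factor $O(R)$ on the ball. This dominates $m_RH$ by a product of two weights whose norms have product $\lesssim R^{1+(k+1)/2}\lambda^{2\alpha}\le R^{k+1}\lambda^{2\beta}$.

For type 2 put $y=\nu_2/\lambda$. The local Bernstein inequality bounds $m_R$ of (6) by $y\lambda^n\prod_i\|G_i\|_{L^2(B(x,R/\lambda))}$, up to rapidly decaying tails. By (5) and the energy bound, the product of the norms of the two weights is
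$$\lesssim\lambda^{2\alpha}y^{3-2s}\min\big((Ry)^{k+1},\lambda\big).$$
In Case I this is summable in $y$. In Case II use $\min(y^3,\lambda)\le y^{7/4}\lambda^{5/12}$. In both cases the sum is $\lesssim R^{k+1}\lambda^{2\beta}$.

Type 3 is treated like type 1 if $\nu_1\le\lambda$, and like type 2 otherwise. Its gain absorbs all frequency ratios.

Translation adds $i(p(U_\nu(x),D)-p(U_\nu(x-y),D))\tau_yG$ to $H$, which is estimated like type 1. Multipliers are superpositions of translations. ∎

In particular $\partial u_\nu$ and $\nu u_\nu$ are real parts of waves of size $O(\varepsilon)$. Fix $\nu$-weights
$$\mathfrak h_\nu\ge\sum_{\nu'\le\nu}\big(\nu'|u_{\nu'}|+|\partial u_{\nu'}|+\nu'^{-1}|\nabla\partial u_{\nu'}|\big),\qquad\|\mathfrak h_\nu\|_\nu\lesssim\varepsilon\nu^\alpha .$$
The chain rule gives $[\partial\nabla^ja]_{\nu_1}\lesssim\nu_1^{j+\alpha}$ for the coefficients in (6).

**Operator norms.** Fix $P=P^{\lambda,\Lambda}$ with $\Lambda\le\lambda$, and let
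$$\mathcal DA=\partial_tA+i[P,A].$$
This derivation commutes with adjoints. Operators may act on $\ell^2$-valued functions.

An operator has *range* $\rho$ if it enlarges supports by at most $\rho$. For such $A$, a $\nu$-weight $h$ and a scalar function $a$,
$$\|h^jAh^{-j}\|\lesssim(1+\nu\rho)^{|j|}\|A\|,\qquad\|[a,A]\|\lesssim\rho\|\nabla a\|_\infty\|A\|.\tag{7}$$
Both bounds follow by tiling space with cubes of side $\rho$, and so the second also holds locally. We use three norms. In them $\|Z_j(t)\|\le1$, and $h_j,h_j'$ are $\nu_j$-weights with $\nu_j\lesssim\Lambda$.

* $|A|_4=\inf\sum\ell_j^4\sup_t\|A_j\|$ over all $A=\sum A_j$, where $A_j$ has range $\ell_j/\lambda$ and $\ell_j\ge1$.
* $\|A\|_{\mathcal W}$ is the larger of the two infima of $\sum\|h_j\|_{\nu_j}$ over representations $\sum Z_jh_j$ of $A$ and of $A^*$.
* $\|A\|_{\mathcal N}=\inf\sum\nu_j^c\|h_j\|_{\nu_j}\|h'_j\|_{\nu_j}$ over all $A=\sum h_jZ_jh_j'$.

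The norm $\mathcal N$ measures balanced errors. By (7), a product of total range $\ell/\lambda$, with two factors dominated by $\nu$-weights $h,h'$ and the others of norm at most 1, has $\mathcal N$ norm $\lesssim\ell^2\nu^c\|h\|_\nu\|h'\|_\nu$.

**Words.** A *$\nu$-word*, $\nu\lesssim\Lambda$, is an operator $E=|E|A_1GA_2$ with $|E|\ge0$ a constant. Here $G$ is a $\nu$-wave of size 1 or its conjugate. Each $A_i$ is a product of functions and of time-independent Fourier multipliers of finite range, all of norm at most 1. The *length* and *roughness* of $E$ are
$$\ell=1+\lambda\sum(\text{ranges}),\qquad B=1+\nu^{-\beta}\sum_a[\partial a]_\nu,$$
where $a$ runs over the function factors of $A_1,A_2$.

**Lemma 4.** Let $m$ be a multiplier of norm at most 1 and range $\ell/\lambda$, and let $\nu\lesssim\Lambda$. Then
$$\mathcal Dm=Z+\sum_{\nu<\nu'\le\Lambda}(Z_{\nu'}+E_{\nu'}).$$
The operator $Z$ is locally dominated by $\ell\mathfrak h_\nu$, and $Z_{\nu'}$ by $\ell\nu'^{-1}\mathfrak h_{\nu'}^2$. The operator $E_{\nu'}$ is a superposition of $\nu'$-words of total size $O(\varepsilon\ell)$ and roughness $O(1)$. All ranges are $O((1+\ell)/\lambda)$, up to rapidly decaying tails.

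*Proof.* By the kernel formula for $P$ it suffices to expand $\lambda[a(U_\Lambda),m]$ for smooth $a$. Telescope $a(U_\Lambda)=a(U_\nu)+\sum a_{\nu'}u_{\nu'}$. By (7) the first term gives $Z$, and $\lambda[a_{\nu'},m]u_{\nu'}$ gives $Z_{\nu'}$.

There remains $\lambda a_{\nu'}[u_{\nu'},m]$. If $\nu'\ell\ge\lambda$, both terms of the commutator are words of size $\lesssim\varepsilon\lambda/\nu'\le\varepsilon\ell$. Otherwise write $u_{\nu'}=u_{\nu'}*\varrho$, with $\varrho$ Schwartz at scale $1/\nu'$. Then $[u_{\nu'},m]=\int(\tau_zu_{\nu'})m_z\,dz$, where the kernel of $m_z$ is that of $m$ times $\varrho(z)-\varrho(z-y)$. Localized to $|y|\le\ell/\lambda$, this factor has Fourier algebra norm $\lesssim(\nu'\ell/\lambda)\nu'^n\langle\nu'z\rangle^{-N}$. This bounds $\|m_z\|$, and Lemma 3 handles the translations. ∎

## 4. Balanced normal forms

**Lemma 5.** A $\nu$-wave $G$ of size 1, $\nu\lesssim\Lambda$, can be written as
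$$G=\sum_im_i'(\mathcal D\phi_i)m_i+\mathcal R,\qquad\|\mathcal R\|_{\mathcal N}\lesssim\nu^{-c}.$$
The multipliers have norm at most 1 and range $\ell_i/\lambda$, with $\ell_i\ge1$. The $\phi_i$ are diagonal matrices of functions, and
$$[\phi_i]_\nu+\nu^{-1}[\partial\phi_i]_\nu\le t_i\nu^{\alpha-1},\qquad|\phi_i|\le t_i\nu^{-\delta},\qquad\mathcal T:=\sum\ell_i^7t_i\lesssim\nu^{\delta/4}.$$

*Proof.* Let $\mathbf B(\sigma)$ be the operator sending $f$ to the bilinear multiplier with symbol $\sigma(U_\nu(x),\eta,\xi)$ applied to $(G,f)$. Put
$$\Omega=p(\eta)+p_\lambda(\xi)-p_\lambda(\xi+\eta).$$

*Step 1: a single function.* Suppose $\sigma(U,\eta)$ is supported in a set of $\eta$ of measure $\lesssim\nu^n\theta^{n-1}$. Suppose also that $\sigma$ and $\partial_U\sigma$ are bounded and smooth at scale $\nu\theta$ in $\eta$. By Plancherel and Cauchy–Schwarz,
$$|\sigma(U,D)G|\lesssim\theta^{(n-1)/2}\sum_{R\ge1/\theta}(R\theta)^{-N}m_RG.\tag{8}$$
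The right side is dominated by a $\nu\theta$-weight of norm $\lesssim\theta^\gamma\nu^\alpha$. Inequality (8) also applies to $H$. So $\phi=\sigma(U_\nu,D)G$ satisfies $[\phi]_\nu+\nu^{-1}[\partial\phi]_\nu\lesssim\theta^{\gamma-d}\nu^\alpha$. Moreover
$$\|\mathcal D\phi-\mathbf B(-i\Omega\sigma)\|_{\mathcal N}\lesssim\theta^{\gamma-d}\nu^{1-\delta+c}.\tag{9}$$
To see this, substitute $\partial_tG=-ip(U_\nu,D)G+H$. In every kernel, freeze the coefficients at $U_\nu(x)$. The frozen expression is exactly $\mathbf B(-i\Omega\sigma)$. The kernel of $[P,\phi]$ contains the difference $\phi(x-y)-\phi(x)$, so the errors are dominated by:

* $\sigma(U_\nu,D)H$;
* $\theta^{-d}\mathfrak h_\nu$ times the weight in (8);
* $\nu'^{-1}\mathfrak h_{\nu'}$ times the weight of $\nabla\phi$, for $\nu\lesssim\nu'\lesssim\Lambda$.

Since $2\alpha\le2\beta=1-\delta$, these give (9). The weights do not depend on $\sigma$.

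*Step 2: the resonance function.* Let $\tau\in[0,1]$ be the average of $F'$ between $p(\xi)/\lambda$ and $p(\xi+\eta)/\lambda$. Then
$$\Omega=(1-\tau)p(\eta)+\tau\big(p(\eta)+p(\xi)-p(\xi+\eta)\big).$$
Hence $\Omega\gtrsim\nu$ unless $|\xi|\sim\lambda$, and in that region $\Omega\gtrsim\nu\angle(\xi,\eta)^2$ by (3). As a function of $(\eta/\nu,\xi/\lambda)$, the quotient $\Omega/\nu$ is nonnegative with bounded derivatives. Its gradient is therefore $O((\Omega/\nu)^{1/2})$. So where $\Omega\gtrsim\nu\theta^2$, the symbol $\nu\theta^2/\Omega$ is bounded and smooth at scales $(\nu\theta,\lambda\theta)$.

*Step 3: the resonant part.* Let $\chi_{\le\theta}=\sum_\omega\chi_\omega(\eta)m_\omega(\xi)$. Here the $m_\omega$ partition the region $|\xi|\sim\lambda$ into sectors of aperture $\theta$, and $\chi_\omega=1$ on a wider sector. The outputs of the terms of $\mathbf B(\chi_{\le\theta})$ lie in boundedly overlapping sectors. By (7) and (8), $\|\mathbf B(\chi_{\le\theta})f\|_2\lesssim\|hf\|_2$, where $h$ is the $\nu\theta$-weight from Step 1. For $\theta\approx\nu^{-b}$, (2) puts this operator in $\mathcal R$.

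*Step 4: the other angles.* What remains is a sum of symbols $\chi_\theta$, $\nu^{-b}\lesssim\theta\le1$. They are independent of $U$, and $\Omega\gtrsim\nu\theta^2$ on their supports.

Partition $\xi$-space smoothly into cubes $Q$ of side $\lambda\theta$. On each cube expand $i\chi_\theta/\Omega$ in a rapidly convergent Fourier series $\sum_l\sigma_{Q,l}(U,\eta)m_{Q,l}(\xi)$. The output of $\mathbf B(\chi_\theta)$ coming from $Q$ lies in a tube. Let $m_Q'$ be a cutoff equal to 1 on it. These cutoffs have overlap $O(1/\theta)$, and
$$\mathbf B(\chi_\theta)=\sum_l\sum_Qm_Q'\,\mathbf B(-i\Omega\sigma_{Q,l})\,m_{Q,l}.$$
Regard the inner sum as a row times a diagonal matrix times a column. The row has norm $O(\theta^{-1/2})$ and the column has norm $O(1)$. In particular the number of cubes never enters.

Apply (9) to the diagonal entries. Then cut the kernels of the row and column dyadically into pieces of range $2^j\langle l\rangle/(\lambda\theta)$, whose norms decay like $2^{-jN}$. All losses are absolute powers of $\theta$, so (2) completes the proof. ∎

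We now iterate. Truncating the amplitude of each correction makes the iteration converge, with a loss that does not worsen as $\delta\to0$.

**Proposition 6.** Let $0<\kappa\le1$. Define the *cost* of a $\nu$-word $E$ by $\mathfrak c=|E|\nu^{-c}(\ell^2B+\ell^6/\kappa)$. Then $E=\mathcal D\Phi+\mathcal R$, with
$$|\Phi|_4\lesssim\kappa^2\mathfrak c,\qquad\|\Phi\|_{\mathcal W}\lesssim\nu^{-1/2}\mathfrak c,\qquad\|[\nabla,\Phi]\|_{\mathcal W}\lesssim\Lambda^{\beta+c}\mathfrak c,\qquad\|\mathcal R\|_{\mathcal N}\lesssim\mathfrak c .$$

*Proof.* Take $|E|=1$. Apply Lemma 5 to $G$, or its adjoint if $G$ is a conjugate wave. Entry by entry, put
$$\kappa_i=\kappa\nu^{-c}\ell^{-4}t_i/\mathcal T,\qquad\hat\phi_i=\phi_i(1+|\phi_i|^2/\kappa_i^2)^{-1/2},\qquad\Phi^{(1)}=\sum_iA_1m_i'\hat\phi_im_iA_2.$$
Then
$$|\hat\phi_i|\le\min(\kappa_i,|\phi_i|),\qquad|\partial\hat\phi_i|\lesssim|\partial\phi_i|,\qquad|\partial(\phi_i-\hat\phi_i)|\lesssim\kappa_i^{-1}|\phi_i||\partial\phi_i|.$$
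By (7), $\Phi^{(1)}$ satisfies the three bounds claimed for $\Phi$.

Expand $E-\mathcal D\Phi^{(1)}$ by the Leibniz rule and Lemma 4. For a function $a$, the operator $\mathcal Da$ is dominated by a weight for $\partial a$. The balanced terms are as follows.

| Source | Bound in $\mathcal N$ |
|---|---|
| remainder in Lemma 5 | $\ell^2\nu^{-c}$ |
| $\mathcal D(\phi_i-\hat\phi_i)$ | $\kappa^{-1}\ell^6\mathcal T^2\nu^{2c-2\delta}$ |
| function factors of $A_1,A_2$, and the terms $Z$ | $(\ell^2B+\ell^3)\mathcal T\nu^{c-3\delta/2}$ |
| the terms $Z_{\nu'}$ | $\sum_i(\ell\ell_i)^3\kappa_i\,\nu^{c-2\delta}$ |

Each is $O(\mathfrak c)$ by (2).

The remaining terms are $\nu'$-words with $\nu'>\nu$. For given $i,\nu'$ they have size $\lesssim\varepsilon\ell\ell_i\kappa_i$, length $\lesssim\ell\ell_i$, and roughness $\lesssim B+t_i\nu^{-\delta/2}/\kappa_i$. Their total cost is
$$\lesssim\varepsilon\nu^{-c}\sum_i\Big((\ell\ell_i)^3(\kappa_iB+t_i\nu^{-\delta/2})+(\ell\ell_i)^7\kappa_i/\kappa\Big)\lesssim\varepsilon\,\mathfrak c.$$
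Repeat the construction on these words and sum the geometric series. ∎

A gradient operator splits as $\sum_{\nu\le\Lambda}E_\nu$ according to the frequency of its factor $\partial U_\Lambda$. In $E_\nu$, replace $U_\Lambda$ by $U_\nu$ in the coefficients. The error is dominated by $\sum_{\nu'>\nu}\nu'^{-1}\mathfrak h_{\nu'}\mathfrak h_\nu$, so it is balanced. What is left is a superposition of $\nu$-words. Therefore:

**(G)** Proposition 6 applies to the part $\sum_{\nu\ge\nu_*}E_\nu$ of a gradient operator, with $\mathfrak c=\varepsilon\nu_*^{-c}/\kappa$.

In particular, $\mathcal DV_j$ is a gradient operator for each component $V_j=i[P,x_j]=\mathrm{Op}^s(\partial_{\xi_j}p_\lambda)$ of the *velocity*. Taking $\tilde V_j=V_j-\operatorname{Re}\Phi$ gives self-adjoint operators with
$$|\tilde V-V|_4\lesssim\kappa,\qquad\|\mathcal D\tilde V\|_{\mathcal N}\lesssim\kappa^{-1},\qquad\|[\nabla,\tilde V]\|_{\mathcal W}\lesssim\kappa^{-1}\Lambda^{\beta+c}.\tag{10}$$

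We also need weighted bounds for exponentials. If $A=A^*$, $|A|_4\lesssim1$, and $h$ is a $\nu$-weight with $\nu\lesssim\lambda$, then
$$\|h^je^{i\tau A}h^{-j}\|\lesssim(1+|\tau|\nu/\lambda)^{|j|},\qquad|j|\le4.\tag{11}$$
Indeed, (7) gives $\|h^jAh^{-j}-A\|\lesssim\nu/\lambda$, which proves (11) for $|\tau|\nu\le\lambda$. Otherwise replace $h$ by the least $(\lambda/|\tau|)$-weight above it, which is at most $(|\tau|\nu/\lambda)h$. The same replacement shows that a product of boundedly many such exponentials incurs the loss only once.

## 5. The collision estimate

Let $f_1,f_2$ be free solutions at frequencies $\lambda_1=\mu$ and $\lambda_2=\lambda$. Put $G=\tilde\Delta_\mu f_1$ and $\mu_*=\min(\mu,\lambda)$. Let $K$ be the best constant in (5) for this pair. It is finite.

Fix a large number $J$. Given $R$ and $r_0$, put
$$\theta=\frac1{JR},\qquad r=r_0+\frac1{\mu_*\theta},\qquad\kappa=J^{-n}\theta^{1.03}.$$
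If $r\ge\theta^k$, then (5) holds trivially for $(R,r_0)$ with a constant $C_J$. So assume $r\le\theta^k$. Then $\mu_*\ge\theta^{-k-1}$.

We work on $L^2(\mathbb R^n_x\times\mathbb R^n_y)$. Let $P^{(i)}=P^{\lambda_i,\Lambda_i}$ act in the $i$-th variable, with velocity $V^{(i)}$. Let $\tilde V^{(i)}$ be a self-adjoint correction with $|\tilde V^{(i)}-V^{(i)}|_4\lesssim\kappa$. Put
$$W=V^{(1)}-V^{(2)},\qquad\tilde W=\tilde V^{(1)}-\tilde V^{(2)}.$$
Choose a smooth partition $1=\psi_0(w)+\psi(w)+\psi(-w)$, with $\psi$ supported in $[1,\infty)$ and $\psi_0$ in $[-2,2]$. We use a finite family of cutoffs $\mathcal B$.

* **Case I.** Take $\Lambda_i=\lambda_i$, the corrections (10), and $\mathcal B=\psi(\pm\tilde W_j/\theta)$.
* **Case II.** Put $\vartheta=\theta^{0.06}$. Let $\chi=\chi(D_x/\mu)$ be a fattened cutoff with $\chi G=G$, and let $|\tilde\chi-\chi|_4\lesssim\kappa$. Put $\Gamma=\prod_l\psi_0(\tilde W_l/\vartheta)\,\tilde\chi$. Take $\mathcal B=\psi(\pm\tilde W_j/\vartheta)$ and $\mathcal B=\psi(\pm\tilde W_j/\theta)\Gamma$. The $\Lambda_i$ and the corrections are chosen in Section 6.

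We will prove the *crossing estimate*
$$\big\|\langle(x-y)/r\rangle^{-2}\,\mathcal B(G\otimes f_2)\big\|_{L^2_{t,x,y}}^2\lesssim_Jr\theta^{-k}.\tag{12}$$

### 5.1. The crossing estimate implies Theorem 2

Fix $t$ and put $\Psi'=G\otimes f_2$. Tile $y$-space by cubes $Q$ of side $r$ and centre $y_Q$. Among balls of radius $R/\mu$ within distance $O(r)$ of $Q$, choose $B_Q=B(x_Q,R/\mu)$ with the largest mass of $G$. We must bound $\sum_Q\|1_{B_Q\times Q}\Psi'\|^2$.

*Bad cubes.* Consider the oscillation
$$\sup_{x'}|U_{\Lambda_i}(x')-U_{\Lambda_i}(x)|\,(1+|x-x'|/r)^{-2}.$$
It is dominated by a $(1/r)$-weight $o_i$ with $\|o_if_i\|_{L^2}\lesssim r^{1/2+\delta}$. Indeed, frequencies below $1/r$ contribute $r\mathfrak h_{1/r}$. By (B), each higher frequency $\nu$ contributes a weight of norm $\lesssim\nu^{-\delta}r^{1/2}$.

Call $Q$ bad if $o_1(x_Q)>\kappa$ or $o_2(y_Q)>\kappa$. After integration in $t$, the bad cubes contribute
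$$\lesssim\kappa^{-2}\big(\|o_1G\|_{L^2}^2+\|o_2f_2\|_{L^2}^2\big)\lesssim\kappa^{-2}r^{1+2\delta}\lesssim_Jr\theta^{-k}.$$
In Case II the last step uses $r\le\theta^k$.

*Good cubes.* Freeze the coefficients of $W$ at $(x_Q,y_Q)$. This gives commuting Fourier multipliers $W^0_j$ and cutoffs $\mathcal B^0$, in which $\chi$ replaces $\tilde\chi$. They are bounded for the weight
$$\omega_Q=\langle\mu\theta(x-x_Q)\rangle^{-2N}\langle(y-y_Q)/r\rangle^{-2N}.$$
The partition of unity writes $\Psi'$ as a sum of such multipliers applied to the $\mathcal B^0\Psi'$, plus a slow part whose symbol is supported in $|W^0|\lesssim\theta$.

The map $\nabla_\xi p$ embeds the unit sphere. So for each $y$-frequency, the $x$-frequencies of the slow part lie in a tube of radius $O(\mu\theta)$. Bernstein's inequality in the $n-1$ transverse directions bounds its norm on $B_Q\times Q$ by
$$C(R\theta)^{(n-1)/2}\|\omega_Q\Psi'\|=CJ^{-(n-1)/2}\|\omega_Q\Psi'\|.$$
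The weight is inserted by commuting the polynomial $\omega_Q^{-1}$ through the multiplier, which does not enlarge the support of the symbol.

Define the $(1/r)$-weight
$$h(y)=\sup_z(1+|y-z|/r)^{-1}\|(1+\mu\theta|\cdot-z|)^{-4}G\|_2.$$
Then $\sum_Q\|\omega_Q\Psi'\|^2\lesssim\|hf_2\|^2$. We also claim
$$\Big(\sum_{Q\text{ good}}\|\omega_Q(\mathcal B-\mathcal B^0)\Psi'\|^2\Big)^{1/2}\lesssim\frac\kappa\theta\log\frac1\theta\;\|hf_2\|.$$
To prove this, truncate $\psi(\cdot/\theta)$ outside the spectra and use Fourier inversion. The Fourier transform has $L^1$ norm $O(\log\theta^{-1})$ and decays rapidly for $|\tau|>1/\theta$. Apply Duhamel's formula, keeping the frozen exponentials on the left.

Each resulting term contains $\tilde V-V$, $V-V^0$ or $\tilde\chi-\chi$. This gives a factor $\kappa$, and $V-V^0$ also costs two powers of decay of $\omega_Q$. The operators to the right are independent of $Q$ and are tensor products of operators in $x$ and in $y$. Apply (11) to each factor, with the weights in the definition of $h$, and sum over $Q$. This proves the claim.

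Finally $h\lesssim\sum_{j,l\ge0}2^{-4j-l}M_{2^jJR/\mu,\,2^lr}G$. Since $k<7$, this gives $\|hf_2\|_{L^2}\lesssim Kr^{1/2}(JR)^{k/2}$. Also $\sum_Q\omega_Q^2\lesssim\langle(x-y)/r\rangle^{-4}$ and $r\le J(r_0+R/\mu_*)$. So (12) yields
$$K\le CJ^{-(n-1)/2}J^{(k+1)/2}K+C_J=CJ^{-\gamma}K+C_J,$$
with $C$ independent of $J$. Since $\gamma>0$, a large $J$ proves Theorem 2.

### 5.2. An interaction Morawetz inequality

Suppose the left factor of $\mathcal B$ is $\psi(\tilde W_j/\theta')$, with $\theta'\in\{\theta,\vartheta\}$. The other sign is symmetric. Put
$$z=x-y,\qquad r'=C'r\log\tfrac1\theta,\qquad\varphi=\arctan(z_j/r'),\qquad a=\varphi\zeta^2 .$$
If $\mathcal B$ contains $\Gamma$, take $\zeta=\langle z/r_1\rangle^{-1}$ with $r_1=\theta^{1.05}$. Otherwise take $\zeta=1$. Let $L=\partial_t+iP^{(1)}+iP^{(2)}$, and let $\mathcal D$ be the corresponding derivation. For $\Psi$ bounded in $L^\infty L^2$ we claim
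$$\frac{\theta'}{r'}\|\langle z/r\rangle^{-2}\mathcal B\Psi\|_{L^2}^2\lesssim1+\|L\Psi\|_{L^1L^2}+\Big|\int\langle a(\mathcal D\mathcal B)\Psi,\mathcal B\Psi\rangle\Big|+\Big|\int\langle\varphi\nabla(\zeta^2)\cdot W\mathcal B\Psi,\mathcal B\Psi\rangle\Big|.\tag{13}$$

To prove it, differentiate the bounded quantity $\langle a\mathcal B\Psi,\mathcal B\Psi\rangle$. Put $\rho^2=\zeta^2\partial_j\varphi$. Taylor expansion in the kernels gives
$$\mathcal Da=\rho W_j\rho+\varphi\nabla(\zeta^2)\cdot W+\rho\,O\big((\mu_*r')^{-1}\big)\rho+O(1).$$
The last term occurs only if $\zeta\ne1$, and is $O(\mu_*^{-1}r_1^{-2})$.

On the spectrum of $\tilde W_j$, choose a smooth $e\ge\theta'/2$ with $e(w)=w$ for $w\ge\theta'$. It can be extended so that $\int|\tau|\langle\theta\tau\rangle^2|\hat e|\lesssim\log\theta^{-1}$. Then $\tilde W_j\mathcal B=e(\tilde W_j)\mathcal B$. The proof of (11) and Duhamel's formula give
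$$\|\rho\,e(\tilde W_j)\rho^{-1}-e(\tilde W_j)\|\lesssim(\mu_*r')^{-1}\log\theta^{-1}\le\theta/C'.$$
Also $\rho W_j\rho=\rho^2\tilde W_j+\rho\,O(\kappa+\theta/C')\rho$. For large $J$ and $C'$ we conclude that
$$\langle\rho W_j\rho\,\mathcal B\Psi,\mathcal B\Psi\rangle\ge\tfrac14\theta'\|\rho\mathcal B\Psi\|^2.$$
This proves (13).

### 5.3. Proof of (12) in Case I

Take $\Psi=f_1\otimes f_2$, so that $L\Psi=0$. We use
$$\mathcal De^{i\tau\tilde W_j}=i\int_0^\tau e^{i\tau'\tilde W_j}(\mathcal D\tilde W_j)e^{i(\tau-\tau')\tilde W_j}\,d\tau'.\tag{14}$$
The integration costs $\theta^{-1}$. By (11), moving the two weights of $\mathcal D\tilde W_j$ onto $\Psi$ costs $\theta^{-2}$. By (10), the right side of (13) is therefore $O(\theta^{-3}\kappa^{-1})$.

In the same way, $[\tilde\Delta_\mu,\tilde V^{(1)}]$ is $\mu^{-1}$ times an average of $[\nabla,\tilde V^{(1)}]$ composed with translations. Hence
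$$\|[\mathcal B,\tilde\Delta_\mu]\Psi\|_{L^2}\lesssim\theta^{-2}\kappa^{-1}\mu^{\beta+c-1}.\tag{15}$$
Since $\beta+c<1/2$ and $1/\mu\le r\theta$, the left side of (12) is $\lesssim_Jr\theta^{-5.06}$. This proves (12) with $k=6$.

## 6. Proof of (12) in Case II

For $n=4$ we need $k<2$, so the right side of (13) must be smaller than $\theta^{-1}$ by a power of $\theta$. Two cancellations achieve this. Resonant waves hardly change the velocity, and low frequency waves accelerate two nearby, nearly parallel rays equally.

Let $c_1=c_1(n)\le0.01$ be the constant fixed in Lemma 7, and set $c_0=c_1/8$. Put $\nu_0\approx\theta^{-1.04}$ and $\nu_*\approx\theta^{-4/c}$, and fix $K_0\gg1/c$. Choose
$$\Lambda_i=\lambda_i\ \text{ if }\lambda_i>\theta^{-K_0},\qquad\Lambda_i\approx\lambda_i\theta^{1-c_1/4}\ \text{ otherwise.}$$
Since $\mu_*\ge\theta^{-2.9}$, we have $\nu_0\le\lambda_i\theta\lesssim\Lambda_i$. Write $\lessapprox$ for bounds up to a factor $C_J\theta^{-CK_0\alpha}$.

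Call an operator in one variable *admissible* if it is the sum of one with $\mathcal N$ norm $\lessapprox1$ and one dominated by a single $\min(\nu_*,\Lambda)$-weight of norm $\lessapprox1$.

With $\mathsf v=\nabla_\xi p_\lambda$, the principal symbol of $\mathcal DV_j$ is
$$\mathfrak f_j(U,\partial U,\xi)=\partial_U\mathsf v_j\,(\partial_t+\mathsf v\cdot\nabla)U-\partial_Up_\lambda\,\nabla U\cdot\nabla_\xi\mathsf v_j .$$

**Lemma 7.** The corrections can be chosen so that $\mathcal D\tilde\chi$ is admissible and
$$\mathcal D\tilde V_j=\mathfrak F_j+\theta^{c_1}\cdot(\text{admissible}),\qquad\mathfrak F_j=\mathfrak f_j(U_{\nu_0},\partial U_{\nu_0},D).$$
Their commutators with $\nabla$ have $\mathcal W$ norm $\lesssim_J\theta^{-C}\Lambda^{\beta+c}$.

*Proof.* Remove the frequencies $\nu>\nu_*$ from $\mathcal DV_j$ and $\mathcal D\chi$ by (G). The cost is $\lesssim_J\theta^2$. This constructs $\tilde\chi$.

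For the remaining frequencies, $\nu/\lambda\le\theta^{1/2}$. Replace the operator by its principal symbol, and replace $U_\Lambda$ in the coefficients by $U_{\max(\nu,\nu_0)}$. The relative errors are $O(\nu/\lambda+\nu_0^{-\delta})=O(\theta^{1/2})$. The frequencies $\nu\le\nu_0$ now give $\mathfrak F_j$.

For $\nu_0<\nu\le\min(\nu_*,\Lambda)$, write $\nu u_\nu=2\operatorname{Re}G$ with $G$ a wave, and substitute the equation for $\partial_tG$. The term containing $H$ has $\mathcal N$ norm $O(\nu^{c-\delta})$. Up to adjoints we are left with $\mathbf B(\sigma)$, where
$$\sigma=-i\nu^{-1}\big(\partial_U\mathsf v_j\,\Omega_0-\partial_Up_\lambda\,\partial_{\xi_j}\Omega_0\big),\qquad\Omega_0=p(\eta)-\eta\cdot\mathsf v(\xi).$$
We have $\Omega_0\gtrsim\nu\angle(\xi,\eta)^2$. Nonnegativity gives $\lambda|\nabla_\xi\Omega_0|\lesssim(\nu\Omega_0)^{1/2}$, and so
$$|\sigma|\lesssim(\Omega_0/\nu)^{1/2}.$$
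Put $\theta_0=\theta^{c_1}$ and split $\sigma$ smoothly at $\Omega_0=\nu\theta_0^2$.

*Resonant part.* Its symbol has size $\theta_0$ and is smooth at scale $\theta_0$ in $(U,\eta/\nu,\xi/\lambda)$. By (8), the resulting symbol in $(x,\xi)$ is bounded by $\theta_0h$ with $\|h\|_\nu\lesssim\nu^\alpha$. It is smooth at scales $\theta_0/\nu$ and $\lambda\theta_0$, whose product exceeds 1. Divide by a mollification of $h$ and apply the Calderón–Vaillancourt theorem. This part is thus $\theta_0$ times an admissible operator.

*Nonresonant part.* Here $\Omega=\Omega_0+O(\nu^2/\lambda)\gtrsim\nu\theta_0^2$. Divide by $-i\Omega$ and use Fourier inversion in $\xi$. By (9) with $\theta=1$, the operator becomes $\int(\mathcal D\phi_y)\tau_y\,dy$, with an $\mathcal N$ error $O(\theta_0^{-C}\nu^{c-\delta})$.

Truncate the $\phi_y$ as in Proposition 6, so that $|\int\hat\phi_y\tau_y\,dy|_4\le\kappa\theta_0$. The truncation error in $\mathcal N$ is
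$$\lesssim\theta_0^{-C}\kappa^{-1}\nu^{2\alpha-1+c}\lesssim_J\theta_0^{-C}\theta^{0.009}.$$
Expand $\hat\phi_y\mathcal D\tau_y$ by Lemma 4, at frequency $\min(\nu_*,\Lambda)$. The terms $Z,Z_{\nu'}$ give $\kappa$ times an admissible operator. The words of frequency above $\nu_*$ are removed by Proposition 6, at cost $\lesssim_J\theta_0^{-C}\theta^2$.

The exponent $C$ depends only on $n$. Choose $c_1$ with $(C+1)c_1\le0.009$, sum over the $O(\log\theta^{-1})$ frequencies, and take self-adjoint parts. The commutator bound follows from Proposition 6 and the bounds on $\nabla\phi_y$. ∎

Apply (13) to $\Psi=G\otimes f_2$ if $\mu\le\theta^{-K_0}$, and to $\Psi=f_1\otimes f_2$ otherwise. In the second case the analogue of (15) is $\theta^{-C}\mu^{\beta+c-1}\le\mu^{-1/2}$, which is acceptable. We estimate the terms of (13) in turn.

**The source.** It vanishes unless some $\lambda_i\le\theta^{-K_0}$. Truncating the metric then contributes $\lambda_i\Lambda_i^{\alpha-1}$, and the cutoff in $G$ contributes $\mu^\alpha$. Thus $\|L\Psi\|_{L^2}\lessapprox\theta^{-1+c_1/4}$.

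**Admissible terms.** By (11), moving two $\nu$-weights through all the exponentials costs $(1+\nu/(\lambda_i\theta))^2$. If $\lambda_i\le\theta^{-K_0}$, this is $O(\theta^{-c_1/2})$. Otherwise it is $O(1)$ for $\nu\le\nu_*$ and $O(\nu^c)$ for all $\nu$, and the $\mathcal N$ norm pays for that.

So in (14) the error of Lemma 7 contributes $\lessapprox\theta^{-1+c_1/2}$. Derivatives of $\tilde\chi$ and of the cutoffs at scale $\vartheta$ contribute $\lessapprox\vartheta^{-1}\theta^{-c_1/2}$. This already proves (12) for $\mathcal B=\psi(\pm\tilde W_j/\vartheta)$.

For the last two terms, let $\Gamma^u,\mathcal B^u$ be the cutoffs built from the uncorrected $W,\chi$. They differ from $\Gamma,\mathcal B$ by $O(\kappa/\theta)=O(\theta^{0.03})$. The $W_l$ and $\chi$ commute up to $O(\mu_*^{-\delta})=O(\theta^{1.4})$. These bounds persist after conjugation by $\nu_0$-weights.

**The term with $\nabla(\zeta^2)$.** The commutator bound gives $\|W\mathcal B^u\|\lesssim\vartheta$. The function $\varphi\nabla(\zeta^2)$ is $O(1/r_1)$ and commutes with $W$ up to $O(\theta/r_1)$. Write both copies of $\mathcal B$ as $\mathcal B^u+O(\kappa/\theta)$. Whenever a copy of $\mathcal B^u$ is present, let $W$ act on it. The total is
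$$\lesssim r_1^{-1}\big(\vartheta+(\kappa/\theta)^2+\theta\big)\lesssim\theta^{-0.99}.$$

**The low frequency force.** Put $h=\mathfrak h_{\nu_0}(x)+\mathfrak h_{\nu_0}(y)$. In view of (14) and $|a|\lesssim\zeta$, it suffices to prove
$$\|\zeta(\mathfrak F^{(1)}-\mathfrak F^{(2)})e^{i\tau\tilde W_j}\Gamma\Psi\|\lesssim\langle\theta\tau\rangle^C\theta^{0.01}\|h\Psi\|.\tag{16}$$
Remove the corrections, with error $O(\theta^{0.03})$. Commute $\Gamma^u$ to the left of the exponential, with error $O(\theta^{1.4}/(\theta\vartheta))$.

It remains to bound $\zeta(\mathfrak F^{(1)}-\mathfrak F^{(2)})\Gamma^u$. Freeze its coefficients on products of cubes of side $r_1$, as in Section 5.1. The relative error is $O(r_1^\delta/\vartheta+\nu_0r_1)$. Let the centres be $x_0,y_0$, at distance $\varrho$. The two frozen values of $U$ differ by $O(\varrho^\delta+\nu_0^{-\delta})$.

Evaluate both velocities at one of these values. On the support of the frozen cutoff, $p_\mu=p$ near $\xi$, and
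$$\big|\nabla p(\xi)-F'(p(\xi')/\lambda)\nabla p(\xi')\big|\lesssim\vartheta':=\vartheta+\varrho^\delta+\nu_0^{-\delta}.$$
Take the inner product with $\xi$ and use $\xi\cdot\nabla p(\xi')\le p(\xi)$. This gives $1-F'\lesssim\vartheta'$. Hence $|F''|\lesssim\vartheta'^{1/2}$ and $\angle(\xi,\xi')\lesssim\vartheta'$.

When $F'=1$ and $F''=0$, the symbol $\mathfrak f$ depends on the frequency only through its direction. So the two frozen forces differ by $O((\vartheta'^{1/2}+\nu_0\varrho)h)$. Multiplying by $\zeta\approx r_1/(r_1+\varrho)$ gives
$$O\big((\vartheta^{1/2}+\nu_0^{-\delta/2}+\nu_0r_1)h\big)=O(\theta^{0.01}h).$$
This proves (16).

The right side of (13) is therefore $\lessapprox\theta^{-1+c_1/4}$. For $\alpha\ll c_1/K_0$ we obtain (12) with $k=2-c_1/8$. The constants were chosen in the order $c_1,c_0,c,K_0,\alpha$. This completes the proof of Theorem 2. ∎

## 7. Trilinear estimates

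**Proposition 8.** In each statement $f,f'$ are unit vectors in the indicated spaces, and $E$ is a $\nu$-word.

**(a)** If $\nu\lesssim\lambda$ and $f,f'\in X_\lambda$, then $|\int\langle Ef,f'\rangle dt|\lesssim\mathfrak c$, the cost with $\kappa=1$.

**(b)** If $\lambda'\sim\lambda$, then $\tilde\Delta_{\lambda'}:X_{\lambda'}\to X_\lambda$ is bounded.

**(c)** Suppose $|E|,B\lesssim1$ and the multipliers in $E$ are translations. Let $f'\in X_\lambda$, and put $I=|\int\langle E\tilde\Delta_{\lambda'}f,\tilde\Delta_\lambda f'\rangle dt|$.

* If $\nu\ll\lambda\sim\lambda'$ and $\bar f\in X_{\lambda'}$, then $I\lesssim\ell^d\nu^{-c}$.
* If $\nu\sim\lambda'\gtrsim\lambda$, and $f$ or $\bar f$ lies in $X_{\lambda'}$, then $I\lesssim\ell^dy^d\nu^{-c}$ with $y=\nu/\lambda$. Here we drop the restriction $\nu\lesssim\Lambda$ in the definition of a word.

In every use of (X3) below, a piece of frequency $\nu$ gains a power of $\nu$ and has a trivial bound polynomial in $\nu$. So the logarithm in (X3) is harmless.

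*Proof.* (a) Split $f,f'$ by (X2). Terms containing $f^\sharp$ or $f'^\sharp$ are $O(|E|\ell\nu^{\alpha-1/2})$. For the rest, insert $E=\mathcal D\Phi+\mathcal R$ and use
$$\tfrac d{dt}\langle\Phi f,f'\rangle=\langle(\mathcal D\Phi)f,f'\rangle+\langle\Phi L_\lambda f,f'\rangle+\langle\Phi f,L_\lambda f'\rangle.$$
Proposition 6 bounds every term.

We record a variant. Suppose the test function is $\tilde\Delta f'$ with $f'\in X_{\lambda'}$, $\lambda'\sim\lambda$. Split $f'$ by (X2) at $\lambda$ instead of $\nu$. Then $\|L_\lambda\tilde\Delta f'^\flat\|_{L^2}\lesssim\lambda^{1/2}$, so (a) holds with a loss $(\lambda/\nu)^{1/2}$.

(b) By the atomic structure we may take $f$ to be a free $\lambda'$-solution. Choose nested cutoffs $\Delta^{(j)}$, with $\Delta^{(0)}=\tilde\Delta_{\lambda'}$ and gaps of width $\sim2^{-j}\lambda$. Put $g_j=\Delta^{(j)}f$. Then
$$-iL_\lambda g_j=[P_\lambda,\Delta^{(j)}]g_{j+1}+\Delta^{(j)}(P_\lambda-P_{\lambda'})g_{j+1}-\Delta^{(j)}P_{\lambda'}(1-\Delta^{(j+1)})f.$$

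The first operator is a gradient operator with constants $2^{Cj}$. Fix a large $M$. Its frequencies $\nu\ge2^{Mj}$ contribute $C\varepsilon\|g_{j+1}\|_{X_\lambda}$ by (a). The lower frequencies contribute $C2^{M'j}$ directly in $L^2$. The second operator consists of words of frequency $\sim\lambda$ and size $O(\varepsilon)$.

The third operator equals $\Delta'[\Delta^{(j)},P_{\lambda'}](1-\Delta^{(j+1)})$ for an intermediate cutoff $\Delta'$. Expand the commutator into words and commute $\Delta'$ through each $\nu$-word. Up to balanced terms this gains $2^{Cj}\nu/\lambda$, so the variant of (a) applies. Thus
$$\|g_j\|_{X_\lambda}\le C2^{M'j}+C\varepsilon\|g_{j+1}\|_{X_\lambda}.$$
Since $\|g_j\|_{X_\lambda}\lesssim\lambda$ uniformly in $j$, iteration proves (b) for small $\varepsilon$.

(c) Commute fattened cutoffs next to $G$, with balanced errors, and absorb the other factors of $E$ into $f,f'$. On the output side use $P'=P^{\lambda,\nu}$. On the input side use $P=P^{\lambda',\nu}$, or $-\overline{P^{\lambda',\nu}}$ if $f$ is conjugated. Put $\mathcal D\phi=\partial_t\phi+i(P'\phi-\phi P)$.

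After splitting by (X2), both functions solve the equations for these operators with $L^2$ errors $\lesssim\ell^d\lambda'\nu^{-1/2}$, times $y^d$ in the second case. We repeat Lemma 5 for $\tilde\Delta_\lambda G\tilde\Delta_{\lambda'}$, now with
$$\Omega=\pm p(\pm\eta)\pm'p(\pm'\xi)-p(\xi+\eta).$$

In the first case $|\Omega|\sim\lambda$. Only $\theta=1$ occurs, and the $t_i$ gain a factor $\nu/\lambda$. This compensates for the size of the errors.

In the second case let $\theta$ be the angle between the lines spanned by $\xi$ and $\xi+\eta$. By (3), $\Omega$ has a fixed sign and $|\Omega|\gtrsim\lambda\theta^2$. So $\lambda\theta^2/\Omega$ is smooth at scale $\lambda\theta$, and we use cubes of that side.

For each cube the $\eta$-support has measure $\lesssim\lambda^n\theta^{n-1}$. Thus (8) holds with radii $R\ge y/\theta$ and an extra factor $y^{-n/2}$. The output cutoffs have overlap $O(y^n/\theta)$, so the row has norm $O(y^{n/2}\theta^{-1/2})$. The two powers $y^{\pm n/2}$ cancel, and all other losses are $y^d\theta^{-d}$. Step 3 is unchanged, with double sectors for the input and output.

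In both cases the metric has no frequencies above $\nu$, so derivatives of the multipliers give only terms $Z$. No iteration is needed, and the integration by parts in (a) finishes the proof. ∎

## 8. Proof of Theorem 1

**The linearized estimate.** Put $x_\lambda[v]=\lambda^{s-1}\|w_\lambda[v]\|_{X_\lambda}$. These numbers decay rapidly for $H^\infty$ solutions. Let $A$ be as in Lemma 3. By (B), $A\lesssim\varepsilon$ for $v=\partial u$. By Theorem 2 and (X1), $A\lesssim\sup_\lambda x_\lambda[v]$ in general. We claim
$$x_\lambda[v]\lesssim\lambda^{s-1}\|z_\lambda[v](0)\|_2+\sum_{\lambda'}\min\Big\{\Big(\frac\lambda{\lambda'}\Big)^{1/4},\Big(\frac{\lambda'}\lambda\Big)^N\Big\}\big(\varepsilon x_{\lambda'}[v]+Ax_{\lambda'}[\partial u]\big).\tag{17}$$

For $\lambda=1$ this follows from the flat Duhamel formula and Bernstein's inequality. For $\lambda>1$, test (4) against $f'\in X_\lambda$ and use (X3). In (6) we measure $G_2$ in $X_{\nu_2}+\overline{X_{\nu_2}}$. The other factors have size $O(\varepsilon)$ if $G_2$ comes from $v$, and $O(A)$ otherwise.

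*Gradient operators and type 1.* Proposition 8 gains a power of the lower frequency, which is summable. Use (a) and (b) for an unconjugated input with $\nu_1\ll\lambda$, and (c) in the other cases.

*Type 2.* With $y=\nu_2/\lambda$, Proposition 8(c) gives the factor $y^{2-s+d}\nu_2^{-c}$. This suffices in Case I.

In Case II we have a second bound. By Theorem 2, $\tilde\Delta_\lambda f'$ is dominated by a weight of norm $O(\lambda^{(n-1)/2})$. Pair this weight with $G_2$ and put $G_1$ in $L^2$. This gives the factor $y^{3-2s}\lambda^\alpha$. Take the geometric mean, with exponent $1/(2d+4)$ on the first bound. For small $\alpha$ the result is at most $y^{-1/2}\nu_2^{-c/(4d+8)}$.

*Type 3.* The relevant part of $a$ is dominated by a weight of norm $(\nu_1/\max(\lambda,\nu_2))^N\nu_1^{\alpha-1}$. Pair it with $f'$, and pair the weight of $G_1$ with $G_2$. The resulting factor is
$$(\lambda/\nu_2)^{s-2}\Big(\frac{\nu_1}{\max(\lambda,\nu_2)}\Big)^{N}\nu_1^{-2\delta}(1+\nu_1/\lambda)^{1/2}.$$
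Summing over $\nu_1$, with $N$ large enough, completes the proof of (17).

**Small data.** Let $\sigma>s$, take $N>\sigma+1$, and suppose $\|u[0]\|_{\mathcal H^\sigma}\le\varepsilon_0\ll\varepsilon$. The equation controls $\partial_t^2u(0)$. With $v=\partial u$, (17) gives $\sup_\lambda x_\lambda[\partial u]\lesssim\varepsilon_0$. By Theorem 2, and by integrating $\partial_tu_1$, (B) then holds with $C\varepsilon_0$ in place of $\varepsilon$.

The best constant in (B) is $O(\varepsilon_0)$ at $T=0$. It is continuous in $T$, because $\|z_\nu\|_{L^\infty L^2}$ decays rapidly in $\nu$. So (B) holds as long as the smooth solution exists in $[0,1]$.

Schur's test in (17) now gives
$$\|u[t]\|_{\mathcal H^{\sigma'}}\lesssim\|u[0]\|_{\mathcal H^{\sigma'}}\quad(\sigma'=\sigma,\ \sigma+1),\qquad\|v[t]\|_{\mathcal H^{\sigma-1}}\lesssim\|v[0]\|_{\mathcal H^{\sigma-1}}.\tag{18}$$
Since $\sigma+1>n/2+1$, the classical theory continues the solution to $t=1$.

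**Large data.** We use the standard reduction, as in [ST]. Rescale $u$ to $u(Tt,Tx)$. On each ball of a bounded-overlap cover by balls of fixed size, subtract the mean of $u(0)$ and cut off the data. Since $\sigma>n/2$, the localized data are small once $T$ is small in terms of $M$.

A linear change of variables preserving $t$ makes the constant metric Minkowskian. The resulting equations form a compact family, so the constants above are uniform. By finite speed of propagation the local smooth solutions patch together. Square-summing the local bounds gives (18) on $[0,T]$, with constants depending on $M$.

**Rough data.** Integrating the last bound in (18) along segments of smooth data gives the Lipschitz estimate in $\mathcal H^{\sigma-1}$.

Given data in $\mathcal H^\sigma$, let $u^j$ be the solution with data truncated at frequency $2^j$. Let $(e_j)\in\ell^2$ be a frequency envelope for the data. Then $u^{j+1}-u^j$ is $O(2^{-j}e_j)$ in $\mathcal H^{\sigma-1}$ and $O(2^je_j)$ in $\mathcal H^{\sigma+1}$. As in [IT2], $u^j$ therefore converges in $C([0,T];\mathcal H^\sigma)$, with error $O(\|e_{\ge j}\|_{\ell^2})$.

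The convergence is uniform on compact sets of data, so the limit depends continuously on the data. The limit solves (1), because $\sigma>n/2\ge2$.

Case II proves part (a), with $s_n=(n+1)/2-\alpha$. In Case I, $\delta>0$ is arbitrary and the condition on $n$ does not involve $\delta$. This proves part (b). ∎
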